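\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheoremstyle{st}{9pt}{9pt}{\itshape}{}{}{}{\newline}{}
\newtheoremstyle{df}{9pt}{9pt}{}{}{\itshape}{}{\newline}{}
\theoremstyle{st}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}
\newtheorem*{thmC}{THEOREM C}
\theoremstyle{df}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb R_{\mathcal P}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ft}{F[\![t]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

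\begin{document}

\noindent{\large THE DIRICHLET PROBLEM IN ARBITRARY DIMENSION:\\
CORNERS, QUASIANALYTICITY AND O-MINIMAL STRUCTURES}%
{\renewcommand{\thefootnote}{}\footnote{{\it Mathematics Subject Classification}. 03C64, 32B20, 35C20, 35J25.\\
{\it Keywords and phrases}: o-minimal structures, Dirichlet problem, corner domains, quasianalytic classes, Hardy fields}}

\noindent\hrulefill
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent{\bf Abstract}

\noindent{\it We construct an o-minimal expansion of the real field in which solutions of the Dirichlet problem are definable up to edges and vertices, in every dimension. The result covers analytic data on all polyhedra, on domains bounded by transversal analytic hypersurfaces and on domains with nondegenerate conical points. It extends to second order elliptic equations with analytic coefficients. The angles are subject to no arithmetic condition, and they may vary along edges and with parameters.}

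\section*{Introduction}

A function definable in an o-minimal structure on the real field has a finite geometry: its level sets and its critical set have finitely many components, with bounds that are uniform in parameters (see \cite{vdD}). Kaiser \cite{K1} proposed to study partial differential equations from this point of view. He proved that the Dirichlet solution for semianalytic data on a bounded semianalytic domain in the plane is definable in the o-minimal structure $\R_{\mathcal Q,\exp}$, provided that the angles at the singular boundary points are irrational multiples of $\pi$. The Riemann map is treated in \cite{K2}. Repeated reflection in the boundary arcs puts the solution into a quasianalytic class of Ilyashenko \cite{Il}. The condition on the angles removes the logarithms from its expansion, so that the o-minimality theorem of Kaiser, Rolin and Speissegger \cite{KRS} applies.

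Neither half of this argument is available in higher dimension. There is no reflection principle for a general analytic hypersurface. Along a curved edge the angle varies continuously, so resonances cannot be excluded. Moreover, a point can approach a vertex, an edge and a face at unrelated speeds. Asymptotic expansions at such singularities are known from the work of Kondratiev \cite{Ko}, Dauge \cite{Da} and Costabel--Dauge \cite{CD}. Convergent expansions at exact conical points, for data vanishing near the tip, appear in \cite{CDDM}, and Mosca \cite{Mo} has recently raised the question of a link between o-minimality and potential theory at subanalytic singularities. An expansion alone does not give definability, since it does not see oscillating flat terms. We know of no earlier general definability theorem at singular boundary points in dimension three or more.

In Section 1 we define an expansion $\RP$ of $\R_{\rm an,exp}$, and the three theorems below concern this one structure. We call homogeneous polynomials {\it transversal} if, at every $\xi\ne0$, those which vanish at $\xi$ have linearly independent gradients. A boundary function is {\it analytic} if it extends analytically to a neighbourhood of the boundary.

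\begin{thmA}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain without isolated boundary points and let $h\in C(\partial\Omega)$. Assume one of the following.
\begin{itemize}
\item[a)] $\Omega$ is the interior of a finite union of convex polytopes, and $h$ is analytic.
\item[b)] $\Omega$ is a component of $\{f_1>0,\dots,f_s>0\}$, where the $f_i$ are analytic near $\overline\Omega$. At each boundary point the initial forms of the $f_i$ vanishing there are transversal. The function $h$ is analytic.
\item[c)] $n=2$, $\Omega$ and $h$ are semianalytic, and all angles of $\Omega$ are positive.
\end{itemize}
Then the Dirichlet solution for $h$ is definable in $\RP$. So is every $u\in C^2(\Omega)\cap C(\overline\Omega)$ with boundary values $h$ that solves a linear second order elliptic equation whose coefficients and right hand side are real analytic near $\overline\Omega$.
\end{thmA}

Condition b) holds when the hypersurfaces $f_i=0$ are smooth and meet transversally. By Sard's theorem this is the generic situation. It also allows vertices such as that of $\{x^4+y^4+x^5<z^4\}$. The three cases are instances of Theorem \ref{main}, which treats iterated conical singularities of any depth. We can also let the domain move.

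\begin{thmB}
Let $P\subset\R^m$ be compact and semianalytic, let $B\subset\R^n$ be a closed ball, and let $f_1,\dots,f_s,h$ be analytic near $B\times P$. Assume for all $p\in P$ that the set $\{x\in B\mid f_i(x,p)\ge0\text{ for all }i\}$ lies in the interior of $B$, and that at each of its points the gradients $\nabla_xf_i$ of the vanishing $f_i$ are linearly independent. Let $u_p$ be the Dirichlet solution for $h(\cdot,p)$ on $\Omega_p=\{x\in B\mid f_i(x,p)>0\text{ for all }i\}$. Then $(x,p)\mapsto u_p(x)$ is definable in $\RP$.
\end{thmB}

\begin{thmC}
The structure $\RP$ is o-minimal.
\end{thmC}

In particular, isolated critical points of a Dirichlet solution, a Green function or an eigenfunction cannot accumulate at an edge or a vertex of such a domain. We do not treat all subanalytic domains: cusps, and arbitrary subanalytic boundary functions in dimension $n\ge3$, are outside the scope of the proof.

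The link between the theorems is the operator which sends a solution at scale $1$ to the same solution at scale $e^{-w}$ near a boundary point. We continue it to complex $w$ by rotating the radial variable. This is complex scaling, as used on cylindrical ends for instance by Kalvin \cite{Ka}, but here the angle of rotation has to approach $\pi/2$. The resulting operator valued function is what we call a passage. Near an iterated corner the solution is a product of finitely many passages, and $\RP$ is generated by such products.

Theorem C rests on Wilkie's theorem of the complement \cite{W2}. As in \cite{W1} we study nonstandard solutions of nonsingular systems, and we use Khovanskii's form of Rolle's theorem \cite{Kh}. The Hardy fields of Section 1 are modelled on those of Speissegger \cite{Sp} and Galal--Kaiser--Speissegger \cite{GKS}. From OpenAI's work on limit cycles \cite{OA} we take the word passage, the plan of treating the scales one at a time on nested complex domains, and the reduction of uniform bounds to the finiteness of a single solution set. No result of \cite{OA} is assumed. Our elimination of a scale is carried out in a Tate algebra, and it needs complex analysis only along curves.

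The paper is organized as follows. Section 1 contains the complex analysis and the definition of $\RP$. In Section 2 we prove Theorem C. Section 3 introduces corner charts. In Section 4 we prove Theorems A and B and give applications.

\medskip\noindent{\it Notation}

\noindent The letter $C$ denotes positive constants which may change from line to line. Banach spaces are real, and they are complexified when the arguments are complex. A Hardy field is a field of germs of real functions at $+\infty$ which is closed under differentiation. We write $B(0,\rho)$ for the open ball of radius $\rho$.

\section{Admissible domains and passages}

We introduce domains slightly smaller than a half plane, and Hardy fields whose real asymptotics persist on them. Then we define passages.

\begin{dfn}
A {\it gauge} is a bounded continuous nonincreasing function $\vartheta\colon\R_{>0}\to\R_{>0}$ such that $r\vartheta(r)$ is nondecreasing and $\int_1^\infty\vartheta(r)\,dr/r<\infty$. An {\it admissible domain} is a set
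\[\mathcal U(\vartheta)=\{t\in\C\mid\Re t>|t|\vartheta(|t|)\}.\]
A statement holds {\it far out} if it holds on some admissible domain. Asymptotic relations then refer to $|t|\to\infty$.
\end{dfn}

An admissible domain contains, with each point, the vertical segment and the circular arc joining it to the real axis. Let $\vartheta_0>0$ be bounded and nonincreasing with $\int_1^\infty\vartheta_0\,dr/r<\infty$. Its mean $r^{-1}\int_0^r\vartheta_0$ is a gauge that dominates it, and there is even a gauge $\vartheta$ with $\vartheta_0=o(\vartheta)$. Hence $\vartheta_0(|t|)=o(\cos\arg t)$ far out.

\begin{lem}\label{PL}
Let $f$ be holomorphic and $O(e^{C\Re t})$ far out. If $f=O(e^{-Nt})$ on the real axis, then $f=O(e^{-(N-1)\Re t})$ far out. If the real estimate holds for every $N$, then $f=0$.
\end{lem}

\begin{proof}
We may assume that $|f|\le1$ on the closure of $\mathcal U(\vartheta)$ and that $N\ge0$. Put
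\[\psi(t)=4\int_0^\infty\frac{t}{t+s}\,\vartheta(s)\,ds=o(|t|).\]
We have $\Re\frac t{t+s}=(|t|^2+s\Re t)/|t+s|^2$, which is positive, and at least $1/4$ for $s\le|t|$. So $\Re\psi\ge|t|\vartheta(|t|)$. The function $fe^{N(t-\psi)}$ is therefore bounded by $1$ on the boundary. It is bounded on the real axis and of exponential type. By the Phragm\'en--Lindel\"of principle in the two quadrants it is bounded, and hence bounded by $1$. Letting $N\to\infty$ gives the second claim. For the first, $|t+s|^2\ge|t|^2+s^2$ gives
\[\Re\psi(t)\le4|t|\int_0^\infty\frac{\vartheta(|t|s)}{1+s^2}\,ds+o(\Re t).\]
The integral is a nonincreasing function of $r=|t|$ which is integrable at infinity against $dr/r$. Hence $\Re\psi=o(\Re t)$ far out.
\end{proof}

\begin{dfn}
A Hardy field $F\supset\R(t)$ is {\it tame} if every $f\in F$ is holomorphic far out, and tends to $0$ far out whenever it does so on the real axis. It is {\it slow} if $\log|f|=o(t)$ for all $f\in F\setminus\{0\}$. If $s\in F$ tends to $+\infty$, we say that $F$ is tame or slow {\it in $s$} when this holds for its elements as functions of $s$.
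\end{dfn}

Let $F$ be tame and let $f\in F\setminus\{0\}$ tend to $0$. If $f=O(t^{-\delta})$ for some $\delta>0$, then a bound of this form holds far out, since $tf^q\to0$ for some integer $q$. Otherwise $tf'/f\to0$, also far out, and so $f(re^{i\varphi})\sim f(r)$. We then say that $f$ {\it varies slowly}.

\begin{lem}\label{tame}
Let $F$ be tame and let $f\in F$ tend to $0$.
\begin{itemize}
\item[a)] There is a gauge $\vartheta$ with $|\Im f(t)|\le\vartheta(|t|)$ far out.
\item[b)] If $v$ is a real primitive of $f$, then $\Re v=o(\Re t)$ far out.
\item[c)] If $v\in F$, $v\to+\infty$ and $v=O(t)$, then far out $|\arg v|<\pi/2$ and $|v|^{-1/2}+|\Im f|=o(\cos\arg v)$.
\item[d)] If $s\in F$ and $s/t\to+\infty$, then $F$ is tame in $s$.
\end{itemize}
\end{lem}

\begin{proof}
a) We may assume that $f$ varies slowly. Then so does $tf'$, since otherwise $f=O(t^{-\delta})$. Integration along circles gives $|\Im f(re^{i\varphi})|\le Cr|f'(r)|$. The right side is eventually decreasing, and it is integrable against $dr/r$.

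b) By a), $|\Re v(x+iy)-v(x)|\le\int_0^{|y|}\vartheta$, and $v(x)=o(x)$.

c) We have $\arg v(re^{i\varphi})=\int_0^\varphi\Re(tv'/v)\,d\varphi$, and $tv'/v$ has a limit in $[0,1]$. If the limit is less than $1$, then $v$ stays in a sector of opening less than $\pi$. Suppose that it is $1$. If $v/t$ has a positive limit, then $\arg v=\arg t+O(\vartheta(|t|))$ by a). If $v/t\to0$, then $1-tv'/v$ is positive and not integrable against $dt/t$. So it varies slowly, its real part is positive far out, and $|\arg v|\le|\arg t|$. In both cases $\cos\arg v\ge\frac12\cos\arg t$ and $|v|\ge|t|^{1/2}$ far out. Now apply a).

d) The inverse function satisfies $d\log t/d\log s=\eta(t)$, where $\eta=s/(ts')\in F$ has a limit in $[0,1]$. We solve this equation along the circles $|s|=\rho$, starting on the real axis. As long as $t$ is far out, $|t|$ changes by a bounded factor. If $\lim\eta<1$, then $t$ stays in a sector of opening less than $\pi$. If $\lim\eta=1$, then $1-\eta$ is positive and varies slowly, so $|\arg t|\le|\arg s|$. In this case $t$ stays in a given $\mathcal U(\vartheta)$ when $\cos\arg s>\vartheta(t(\rho)/C)$. The last function is integrable against $d\rho/\rho\sim dt/t$. Thus $t(s)$ maps some admissible domain into any given one.
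\end{proof}

\begin{prop}\label{Ft}
Let $F$ be tame and slow. Let $\Ft$ be the set of real germs which are holomorphic and $O(e^{C\Re t})$ far out and have on the real axis an asymptotic expansion $\sum c_\alpha e^{-\alpha t}$, with $c_\alpha\in F$ and finitely many real exponents $\alpha$ below any bound. Then the expansion holds far out to every order and determines the germ. The set $\Ft$ is a tame Hardy field. It is tame and slow in each $s\in\Ft$ with $s/t\to+\infty$.
\end{prop}

\begin{proof}
Lemma \ref{tame} b), applied to $\log|c|$, gives $|c|^{\pm1}\le e^{o(\Re t)}$ far out for $c\in F\setminus\{0\}$. So Lemma \ref{PL} yields the first assertion. A nonzero element is therefore $c_\alpha e^{-\alpha t}(1+O(e^{-\varepsilon\Re t}))$ far out. This shows that it is invertible, and that it tends to $0$ far out if it does so on the real axis. Derivatives are handled by Cauchy's estimate. The last assertion follows from Lemma \ref{tame} d) and $\log|f|=O(t)$.
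\end{proof}

\begin{dfn}
Let $E$ be a Banach space. An {\it exponential polynomial} near $p_0\in\R^m$ is an $E$-valued holomorphic function $Z(w,p)$, defined for $w\in\C$ and $p$ near $p_0$ and real for real arguments, with $q(-\partial_w,p)Z=0$. Here $q(\zeta,p)$ is a monic polynomial in $\zeta$, with coefficients analytic in $p$, {\it whose roots are real for real $p$}.

Let $U\subset\R^m$ be open. An analytic map $T\colon\,]w_0,\infty[\,\times U\to E$ is a {\it passage} if the following holds for every $p_0\in U$.
\begin{itemize}
\item[(P1)] For some $C$ the map $T$ is holomorphic, with $\|T\|\le Ce^{C\Re w}$, on
\[|p-p_0|<1/C,\qquad\Re w>C\big(|w|^{1/2}+|w|\,|\Im p|\big).\]
\item[(P2)] For every $N$ there is an exponential polynomial $Z$ near $p_0$ such that $T-Z=O(e^{-Nw})$ as $w\to+\infty$, uniformly for real $p$ near $p_0$.
\end{itemize}
\end{dfn}

\begin{rem}
For real arguments all derivatives of $T$ and $Z$ are $O(e^{C'w})$, with $C'$ independent of the order. By the Landau--Kolmogorov interpolation inequality every derivative of $T-Z$ is then $O(e^{-(N-1)w})$ near $p_0$. Direct sums of passages are passages.
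\end{rem}

\begin{dfn}
The structure $\RP$ is the expansion of the real field by $\exp$ and all functions
\begin{equation}\label{gen}
(w_1,\dots,w_k,p)\longmapsto\Xi(p)\big[\partial^{\beta_1}T_1(w_1,p),\dots,\partial^{\beta_k}T_k(w_k,p)\big].
\end{equation}
Here the $T_i$ are passages and $\Xi$ is an analytic map into the bounded $k$-linear forms. The $w_i$ are restricted to closed half lines, and $p$ to a compact box, inside the domain of definition. For $k=0$ we get the restricted analytic functions.
\end{dfn}

\section{The o-minimality of $\RP$}

The main task is to show that a square system of equations has finitely many nonsingular solutions. We argue by induction, each time removing the smallest scale $e^{-w}$.

We work in an ultrapower $\R^*$ of $\R$ over a nonprincipal ultrafilter on $\mathbb N$. Paths, neighbourhoods and connected components over $\R^*$ are internal. The constants $C,N,\varepsilon$ are standard, and $o(1)$ means infinitesimal. A path is {\it small} if all its points are infinitesimal.

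\begin{dfn}
A {\it configuration} consists of coordinates $x_1,\dots,x_n$ near $0$, a set $J$ of {\it marked} indices, and for some of the $j\in J$ a passage $T_j(w,x)$ with parameter $x$ near $0$. Its {\it complexity} is $(m,e)$, where $m$ marked indices carry a passage and $e$ do not. We only consider points with $x_j>0$ for $j\in J$. The functions $w_j=1/x_j$, $j\in J$, are the {\it lengths}, and $W=1+\sum w_j$. The algebra $A$ of the configuration is generated by the $w_j$, the $e^{\pm w_j}$, and the functions $\Xi(x)[\partial^{\beta_1}T_{j_1}(w_{j_1},x),\dots]$ as in \eqref{gen}, with $\Xi$ analytic at $0$.

A {\it system} is a tuple $g\in A^r$ together with an $r\times r$ minor $\Delta$ of its Jacobian matrix. We put $M_g=\{g=0,\ \Delta\ne0\}$. The $n-r$ coordinates not used in $\Delta$ are {\it free}. An {\it arc} is the germ of an injective analytic curve $\gamma$ which tends to $0$ and lies in some $M_g$ with $r=n-1$. The arc is {\it good} if the germs $f\circ\gamma$, $f\in A$, generate a Hardy field $\mathcal H_\gamma$ which is tame and slow in every $s\in\mathcal H_\gamma$ such that $s\to+\infty$ and $w_j=o(s)$ for all $j\in J$.
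\end{dfn}

The algebra $A$ is closed under partial derivatives. By (P1) each $f\in A$ is holomorphic and bounded by $Ce^{CW}$ on the complex ball of radius $W^{-3}/C$ around any real point near $0$. Hence if $|g(x)|\le e^{-CW}\Delta(x)^2/C$, Newton's method with the free coordinates fixed converges to a point $\mathcal N(x)\in M_g$. It depends continuously on $x$, and
\begin{equation}\label{newton}
|\mathcal N(x)-x|\le Ce^{CW}|g(x)/\Delta(x)|.
\end{equation}
For a free coordinate $x_i$ let $D_if$ be the Jacobian minor of $(g,f)$ formed with the columns of $\Delta$ and the column $i$. The $D_i$ are derivations of $A$ which annihilate $g$. On $M_g$ they are $\pm\Delta$ times the derivatives in the free coordinates. We write $D^\beta$ for any word in the $D_i$.

\begin{dfn}
Let $a$ be an infinitesimal point and let $O_a$ be the convex subring of $\R^*$ generated by $e^{W(a)}$. For a convex ring $O\supset O_a$ with maximal ideal $\fm$ put
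\[\fp(a,O)=\{f\in A\mid f(a)\in\fm\}.\]
A system is {\it maximal} for $(a,O)$ if its equations lie in $\fp(a,O)$, its minor does not, and $r$ is as large as possible. We then put $\dim(a,O)=n-r$ and call $a'=\mathcal N(a)$ the {\it lift} of $a$. The pair $(a,O)$ is {\it regular} if for every maximal system:
\begin{itemize}
\item[(R1)] each $h\in\fp(a,O)$ vanishes on a neighbourhood of $a'$ in $M_g$;
\item[(R2)] for each $Q\in A\setminus\fp(a,O)$ and each sufficiently small standard box around $0$, the component of $a'$ in the part of $M_g\cap\{Q\ne0\}$ inside the box contains a standard point.
\end{itemize}
\end{dfn}

By \eqref{newton} we have $a'\equiv a\bmod\fm$. By maximality $D_i\fp(a,O)\subset\fp(a,O)$. If $(a,O)$ is regular, every value $f(a')$ is either $0$ or a unit of $O$, and the components in (R2) are standard sets.

\begin{thm}\label{conf}
The following holds in every configuration.
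\begin{itemize}
\item[(F)] Each set $M_g\cap\{Q\ne0\}$, $Q\in A$, has finitely many components in a small box.
\item[(R)] Every pair $(a,O)$ is regular.
\item[(G)] Every arc is good.
\end{itemize}
\end{thm}

We write F$(m,e)$ for (F) in all complexities $(m',e')$ with $m'\le m$ and $e'\le e$.

\begin{lem}\label{morse}
\begin{itemize}
\item[a)] Suppose that, in these complexities, no $M_g$ with $r=n$ contains an infinitesimal point other than $0$. Then {\rm F}$(m,e)$ holds.
\item[b)] {\rm F}$(m,e-1)$ implies {\rm F}$(m,e)$.
\item[c)] Assume {\rm(F)} for a configuration. Then every infinitesimal point $a\ne0$ of a set $Y=M_g\cap\{Q\ne0\}$ is joined by a small path in $Y$ to an arc contained in $Y$.
\end{itemize}
\end{lem}

\begin{proof}
a) Translating the origin to another point of a small closed box does not increase the complexity. So square systems have finitely many nonsingular solutions in the box. Put $\rho=(\Delta Q)^{-2}+W$. The sum of $\rho$, a rational barrier for the box and a generic linear form is a proper Morse function on $M_g\cap\{Q\ne0\}$. It has a minimum on each component, and its critical points are nonsingular solutions of a square system.

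b) Let $j\in J$ carry no passage. In a square system clear the denominators $x_j$ and $e^{-w_j}$, replace $e^{-w_j}$ by a new coordinate $y>0$, and unmark $j$. The nonsingular solutions become simple zeros of $\varphi=\log y+1/x_j$ on finitely many curves $M_g$ of complexity $(m,e-1)$. On these curves the set $\{d\varphi\ne0\}$ has finitely many components, and each contains at most one zero. Apply a).

c) A generic positive definite quadratic form $q$ is a Morse function on $Y\setminus\{0\}$. By (F) it has no critical point there near $0$. For a generic linear form $\ell$, the critical points of $\rho+\ell$ on the level sets of $q|_Y$ form a curve $\Gamma$, covered by finitely many sets $M_{g'}$. Minimizing $\rho+\ell$ on the component of $a$ in its level set, we join $a$ to a point $a''\in\Gamma$ by a small path. By (F), $\Gamma$ has finitely many components and $q$ is piecewise monotone on each. As $q(a'')$ is a positive infinitesimal, $a''$ lies on an arc.
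\end{proof}

For an infinitesimal $X>0$ put
\[O(X)=\{\xi:|\xi|\le X^{-N}\text{ for some }N\},\qquad O_0(X)=\{\xi:|\xi|\le X^{-\varepsilon}\text{ for all }\varepsilon>0\}.\]
We pass from $O_0(X)$ to $O(X)$ in three situations. If $J\ne\emptyset$, let $w$ be the largest length at $a$. Let $\lambda_j$ be the standard part of $w_j/w$ at $a$, and let $J_0=\{j\mid\lambda_j>0\}$.
\begin{itemize}
\item[] {\it Case I.} Some $j\in J_0$ carries a passage, and $O=O_a$.
\item[] {\it Case II.} $J\ne\emptyset$, no $j\in J_0$ carries a passage, and $O=O_a$.
\item[] {\it Case III.} The pair $(a,O')$ is regular, with a maximal system $g^-$ such that $g^-(a)\ne0$. We put $X=|g^-(a)|$ and $O=O(X)$.
\end{itemize}

\begin{prop}\label{stepprop}
In Case I assume Theorem \ref{conf} for all configurations with fewer passages. In Case II assume it for those with the same $m$ and smaller $e$. Then:
\begin{itemize}
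\item[a)] $(a,O)$ satisfies {\rm(R1)}, and in Cases I and III also {\rm(R2)}.
\item[b)] $\dim(a,O)\ge1$ in Cases I and II, and $\dim(a,O)>\dim(a,O')$ in Case III.
\item[c)] If, in Case I or II, $a$ lies on an arc and $\fp(a,O)=\fp(a,\R^*)$, then this arc is good.
\end{itemize}
\end{prop}

\begin{proof}
Fix a maximal system $g$ for $(a,O)$, an element $h\in\fp(a,O)$, and an element $Q\in A\setminus\fp(a,O)$.

\step{Step 1: A base point.} We construct a {\it lower configuration}, with algebra $A^-$ and coordinates $z$ which include $x$. We write $x=\pr(z)$. We also construct a point $b$ on a manifold $\Sigma=M_{g^-}$ of it, and a field $K$, with the following properties, where $O_0=O_0(X)$.
\begin{itemize}
\item[(i)] $a-\pr(b)=O(X^{2\varepsilon})$ for some $\varepsilon>0$.
\item[(ii)] $(b,O_0)$ is regular, $g^-$ is maximal for it, and the free coordinates of $g^-$ are among the $x_i$.
\item[(iii)] $K$ is a real closed field of germs at $b$ of analytic functions on $\Sigma$. It contains the germs from $A^-$, and evaluation at $b$ embeds it in $O_0$.
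\end{itemize}

In Case III we keep the configuration. We let $b$ be the lift of $a$ for $O'$, and $K$ the real closure of the field of germs generated by $A$.

In Cases I and II let $O_0=O_0(e^{-w(a)})$. Unmark $J_0$ and delete its passages. For each length $w_j\ne w$ with $j\in J_0$, put $v_j=w_j-\lambda_jw$ and add one coordinate. If $v_j(a)$ is infinite, add the marked coordinate $1/|v_j|$. Otherwise add $v_j$ minus its standard part. The induction hypothesis applies to the new configuration, and all its lengths are $o(w)$. Let $b$ be the lift of the extended point $a$ for $O_0$. The equations defining the new coordinates hold at $b$, and their Jacobian in these coordinates is a unit of $O_0$. This gives (ii). In Case II we define $K$ as before.

In Case I we need a larger field. An {\it extension} is a finite sequence of steps of two kinds:
\begin{itemize}
\item[($\alpha$)] add a coordinate whose value is infinitesimal and algebraic over the field generated by the values of $A^-$, together with its minimal equation;
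\item[($\beta$)] mark a positive coordinate whose inverse is $o(w)$.
\end{itemize}
After one step the enlarged system still has a minor which is a unit of $O_0$. If this system is maximal, then by (R1) all values of the enlarged algebra are again $0$ or units. If not, the dimension has dropped, and we replace $b$ by the lift of the extended point. This can happen only finitely often. So we reach a point $b$ all of whose extensions satisfy (ii), with manifolds that are locally graphs over $\Sigma$. Let $K$ be the union of their fields of germs. It satisfies (iii), and it contains $e^\xi$ whenever $\xi\in K$ and $\xi(b)=o(w)$.

In Cases I and II we finally put $X=e^{-w(b)}$. Then $O=O(X)$, $O_0=O_0(X)$, and (i) holds.

\step{Step 2: Expansions.} Let $\mathcal B$ be the algebra generated by $A^-$ and the $w_j$. In Case I adjoin also the functions $e^{\alpha v_j}$, $\alpha\in\R$, and $Z(w_j,x)$, $j\in J_0$, where $Z$ is a scalar exponential polynomial whose polynomial $q(\zeta,0)$ is a power of $\zeta$.

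The germs of $\mathcal B$ at $b$ lie in $K$. Indeed, the roots $\zeta_i$ of $q(\cdot,x)$ are real and infinitesimal, so they and the $e^{-\zeta_iw_j}$ lie in $K$. The function $Z(w_j,x)$ is a $K$-linear combination of the $w_j^le^{-\zeta_iw_j}$.

For $j\in J_0$ substitute $e^{-w_j}=X^{\lambda_j}e^{-v_j}$, where $X=e^{-w(z)}$. Replace the derivatives of $T_j$ by those of an exponential polynomial from (P2), and split the latter according to the distinct roots of $q(\cdot,0)$. Its vector coefficients are analytic in $x$ and are absorbed in $\Xi$. For every $f\in A$ and every $N$ we obtain a finite sum
\begin{equation}\label{exp}
f(\pr z)=\sum_\alpha f_\alpha(z)X^\alpha+O(X^N),\qquad f_\alpha\in\mathcal B,
\end{equation}
valid at all infinitesimal $z\in\Sigma$ at which the lower lengths are $o(w)$. In Case II the sum is exact. In Case III it is the single term $f$.

Let $\widehat K$ be the field of series $\sum c_\alpha X^\alpha$ with $c_\alpha\in K$ and finitely many real exponents below any bound. It is real closed and complete. The residue field $O/\fm$ is complete for the $X$-adic valuation, because $\R^*$ is $\aleph_1$-saturated, and it contains $\widehat K$. By \eqref{exp} and Cauchy's estimate, the Taylor series $\hat f(y)$ of $f(\pr b+X^\varepsilon y)$ belongs to the Tate algebra $\mathcal T=\widehat K\langle y_1,\dots,y_n\rangle$ of power series whose coefficients tend to $0$. For finite $y$ it computes this value modulo $\fm$. Write $a=\pr b+X^\varepsilon y_a$, and let $\hat\fp\subset\mathcal T$ be the kernel of evaluation at $y_a$ modulo $\fm$.

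The ring $\mathcal T$ is a Noetherian Jacobson ring whose residue fields at maximal ideals are finite over $\widehat K$ \cite[Chapters 5 and 6]{BGR}. Choose a maximal ideal $\mathfrak n\supset\hat\fp$ with $\hat\Delta\notin\mathfrak n$. The completion of $\mathcal T/(\hat g)$ at $\mathfrak n$ is a formal power series ring in the free coordinates. All $D^\beta\hat h$ lie in $\mathfrak n$, so $\hat h$ is zero in this completion. By Krull's theorem
\begin{equation}\label{krull}
\Theta\hat h\in(\hat g)\qquad\text{for some }\Theta\in\mathcal T\setminus\hat\fp.
\end{equation}

\step{Step 3: Moving to a point with an expansion.} Choose $c$ such that $\hat\Delta\hat Q\Theta$ has order less than $c$ at $y_a$, and let $N$ be large. Drop from $\hat g$ and $\hat\Delta\hat Q\Theta$ all terms of order greater than $N+1$ in $X$. This gives polynomials $G$ and $G_0$ over $K(X^{\R})\subset\R^*$. The set
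\[S=\{y\in(\R^*)^n: |y|\le1,\ |G(y)|\le X^N,\ |G_0(y)|\ge X^c\}\]
contains $y_a$. It is semialgebraic over the real closure of $K(X^\R)$, so each of its semialgebraically connected components has a point over that field \cite[Section 5.3]{BCR}. Hence $y_a$ is joined in $S$ to a point whose class modulo $\fm$ lies in $\widehat K^n$. Truncate this class at a high order to a finite sum $\eta=\sum\eta_iX^{\mu_i}$, with $\eta_i\in K^n$ and $\mu_i\ge0$. Prolong the path by a segment to $\eta$.

Along the path $g=O(X^N)$, while $|\Delta|$, $|Q|$ and $|\Theta|$ are bounded below by a power of $X$ that does not depend on $N$. We take $N$ large in terms of this power and of the exponents $C$ in the bounds for $g$, $Q$, $\Theta$ and their derivatives. Then $\mathcal N$ can be applied along the path. It gives a small path in $M_g\cap\{Q\ne0\}$ from $a'$ to
\[x^\sharp=\mathcal N(x^\flat),\qquad x^\flat=\pr b+X^\varepsilon\eta.\]
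The series $\Theta$ does not vanish at the point corresponding to $x^\sharp$. Differentiating \eqref{krull} we get
\begin{equation}\label{flat}
D^\beta h(x^\sharp)\in\fm\qquad\text{for all standard }\beta.
\end{equation}

\step{Step 4: Letting the base point vary.} By \eqref{exp} and Taylor's formula, $f(x^\flat)$ has an expansion with coefficients in $\mathcal B[\eta_i]$. Let $\ell,\ell'\in K$ be the leading coefficients of $\Delta(x^\flat)$ and $Q(x^\flat)$. After an extension in Case I, the $\eta_i$, $\ell$ and $\ell'$ are algebraic over the germs from $A^-$. Let $Q^-\in A^-$ be the product of the $x_j$, $j\in J$, of the minor of $g^-$, and of the discriminants and the extreme coefficients of the minimal polynomials of these finitely many nonzero germs. Let $\Sigma_0$ be the component of $b$ in $\Sigma\cap\{Q^-\ne0\}$, within a small box. It is standard by (R2). The germs $\eta_i$, $\ell^{\pm1}$, $\ell'^{\pm1}$ extend analytically to $\Sigma_0$. They are bounded there by powers of
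\[\Lambda(z)=Ce^{W^-(z)}/|Q^-(z)|,\]
where $W^-$ is the function $W$ of the lower configuration.

Call $(z,X)$ {\it allowed} if $z$ is joined to $b$ by a small path in $\Sigma_0$ and $\Lambda(z)\le X^{-o(1)}$. In Case I we also require $X=e^{-w(z)}$. In Cases II and III we regard $X$ as an independent infinitesimal. In Case II this means that $e^{-w_j(x)}$, $j\in J_0$, is read as $X^{\lambda_j}e^{\lambda_jw(z)-w_j(x)}$, which changes nothing if $X=e^{-w(z)}$.

A coefficient which vanishes at $b$ vanishes near $b$, by (iii). So it vanishes at every allowed $z$. Therefore the estimates of Step 3 for $g$, $\Delta$ and $Q$ at $x^\flat$ persist at all allowed pairs, and $x^\sharp(z,X)=\mathcal N(x^\flat(z,X))$ is defined. Running Newton's iteration on the expansions, we see that each $f(x^\sharp(z,X))$ has an expansion in $X$ to every order, with coefficients in $\mathcal B[\eta_i,1/\ell]$. By \eqref{flat},
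\begin{equation}\label{zero}
\text{all coefficients of }D^\beta h(x^\sharp(z,X))\text{ vanish at all allowed }z.
\end{equation}

\step{Step 5: Proof of a) in Cases II and III.} Here the expansions come from Taylor's formula alone. Their coefficients are defined on all of $\Sigma_0$, and the constants in the remainders are powers of $\Lambda$. So for some $C$ the point $x^\sharp(z,X)$ is defined, and satisfies $g=0$ and $\Delta Q\ne0$, for all $z\in\Sigma_0$ and $0<X<\Lambda(z)^{-C}$. For fixed $z$ it is holomorphic in $\log X$ on a half plane.

For standard $z$, \eqref{zero} and Lemma \ref{PL} give $D^\beta h(x^\sharp(z,X))=0$ for all $\beta$ and $X$. By transfer this holds at our original pair $(b,X)$ for all internal $\beta$. Thus $h$ vanishes on $M_g$ near $x^\sharp$. By analytic continuation along the path of Step 3 it vanishes near $a'$. In Case III the points $x^\sharp(z,X)$ form a standard connected subset of $M_g\cap\{Q\ne0\}$, which lies in a given box if $\Sigma_0$ is small and $C$ is large. This gives (R2).

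\step{Step 6: Continuation along an arc.} In Case I or II let $\gamma$ be an arc of the lower configuration, possibly enlarged by further coordinates and by lengths which are $o(w)$. Assume that its infinitesimal points are allowed for $X=e^{-w}$, and parametrize it by $t=w$. Let $F$ be the union of the fields $\mathcal H_{\gamma'}$, where $\gamma'$ runs through the extensions of $\gamma$ by steps ($\alpha$) and, in Case I, ($\beta$). These are arcs to which (G) applies. So $F$ is real closed, tame and slow. As in Step 2 it contains the germs of $\mathcal B[\eta_i,1/\ell]$ along $\gamma$.

\medskip\noindent{\bf Claim.} $f(x^\sharp(\gamma(t),e^{-t}))\in\Ft$ for every $f\in A$.

\medskip
The coordinates of $x(t)=\pr\gamma(t)$ lie in $F$ and tend to $0$, and $w_j(t)=\lambda_jt+o(t)$. By Lemma \ref{tame} c), far out the complex ball of radius $|t|^{-4}$ around $x(t)$ is mapped by $x\mapsto(w_j,x)$ into the domain (P1) of $T_j$. By Lemma \ref{tame} b), $\Re w_j(t)=(\lambda_j+o(1))\Re t$. Hence $f$ is holomorphic and $O(e^{C\Re t})$ on this ball, with $C$ depending only on $f$. Since $F$ is slow, $x^\flat-x(t)=O(e^{-\varepsilon\Re t/2})$ far out. So $f(x^\flat)\in\Ft$. By Proposition \ref{Ft} the orders of $g(x^\flat)$ and $\Delta(x^\flat)$ are the same far out as on the real axis. Newton's method therefore converges far out, inside the ball. The Claim follows.

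\step{Step 7: Proof of a) in Case I.} Choose $v>\log\Lambda(b)$ with $v=o(w)$. Add to the lower configuration the marked coordinate $1/v$ and the coordinate $v/w$. The number of passages does not change. The inequality $\Lambda<e^v$ is a sign condition on an element of the enlarged algebra. By Lemma \ref{morse} c) we can join $b$ to an arc $\gamma$ by a small path on which this inequality holds. All points of the path, and all infinitesimal points of $\gamma$, are allowed.

Applying $x^\sharp$, we join $a'$ by a small path in $M_g\cap\{Q\ne0\}$ to the standard curve $\gamma^\sharp(t)=x^\sharp(\gamma(t),e^{-t})$. This gives (R2). By \eqref{zero}, the Claim and Proposition \ref{Ft}, every $D^\beta h\circ\gamma^\sharp$ is the zero germ. These functions are analytic on a common half line, so they all vanish on it. Hence $h$ vanishes on $M_g$ near $\gamma^\sharp$, and so near $a'$.

\step{Step 8: Proof of b).} Let $z\in\Sigma$ range over the cube of radius $X^{\varepsilon/2}$ around $b$ in the free coordinates of $g^-$. These points are allowed, and $x^\sharp-\pr z=O(X^{\varepsilon-o(1)})$. By the Poincar\'e--Miranda theorem the projection of $M_g$ to these coordinates has interior points. So $\dim M_g\ge\dim\Sigma$. In Cases I and II we have $b\ne0$, hence $\dim\Sigma\ge1$ by (F).

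In Case III take $Q=|g^-|^2$, and let the independent parameter $X'$ range over $[X^2,X]$. As $Q(\pr z)=0$, we have $Q(x^\sharp(z,X'))=X'^{\,\mu+o(1)}$ with a fixed $\mu>0$. The same argument, with $Q$ as an additional coordinate, gives $\dim M_g\ge\dim\Sigma+1$.

\step{Step 9: Proof of c).} Let $\gamma_0$ be the arc. By b) its system is maximal for $(a,O)$. Take it as $g$, so that $a'=a$. By Step 8, $\dim\Sigma=1$. By Lemma \ref{morse} c) the point $b$ then lies on an arc $\gamma\subset\Sigma_0$, which is good. The lower lengths are $o(w)$ at $b$, hence along $\gamma$, and so $\log\Lambda=o(w)$ along $\gamma$. Thus Step 6 applies.

The curve $\gamma^\sharp$ tends to $0$ in the one-dimensional manifold $M_g$, and it is joined to $a$ by a small path. So it parametrizes $\gamma_0$, and $\mathcal H_{\gamma_0}\subset\Ft$. This subfield is closed under differentiation with respect to any of its nonconstant elements, since such derivatives are quotients of functions $D_if$. Proposition \ref{Ft} shows that $\gamma_0$ is good.
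\end{proof}

\begin{proof}[Proof of Theorem \ref{conf}]
Suppose first that $(a,O_a)$ is regular, and let $O\supset O_a$. Start with $O'=O_a$ and a maximal system $g^-$. If $g^-(a)$ lies in the maximal ideal of $O$, then $a$ is congruent to its lift modulo this ideal. Then $\fp(a,O)=\fp(a,O')$, and $(a,O)$ is regular. Otherwise Case III replaces $O'$ by a larger subring of $O$, with a regular pair of larger dimension. This stops after at most $n$ steps. Hence
\begin{equation}\label{chain}
\begin{gathered}
(a,O)\text{ is regular and }\dim(a,O)\ge\dim(a,O_a),\\
\text{with equality only if }\fp(a,O)=\fp(a,O_a).
\end{gathered}
\end{equation}

We use induction on $m$. Let $e=0$ and $a\ne0$. If $m=0$, then $A=\R\{x\}$, the ideal $\fp(a,O_a)$ is its maximal ideal, and $(a,O_a)$ is trivially regular. If $m>0$ we are in Case I, so $(a,O_a)$ is regular of positive dimension. In both cases \eqref{chain} gives $\dim(a,\R^*)\ge1$. So $a$ is not a nonsingular solution of a square system. Lemma \ref{morse} a) and b) now give F$(m,e)$ for all $e$.

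We prove (R) and (G) by induction on $e$. By (F), condition (R2) is automatic. So (R) follows from Proposition \ref{stepprop} a) and \eqref{chain}. If $J=\emptyset$, an arc is a branch of an analytic curve, and (G) follows from its Puiseux parametrization. Otherwise let $a$ be an infinitesimal point of the arc. Then $1\le\dim(a,O_a)\le\dim(a,\R^*)\le1$. By \eqref{chain}, Proposition \ref{stepprop} c) applies.
\end{proof}

We use the following form of Wilkie's theorem \cite[Theorem 1.9]{W2}. {\it An expansion of the real field by $C^\infty$ functions defined on the whole spaces $\R^n$ is o-minimal if, for every quantifier free definable set, the number of components of its intersections with affine subspaces is bounded.}

\begin{proof}[Proof of Theorem C]
In \eqref{gen} parametrize the half lines by $c+\xi^2$ and the sides of the box by $c+\delta\xi/(1+\xi^2)$. Let $\mathcal A$ be the class obtained by composition from the resulting functions, the polynomials, $1/(1+\xi^2)$ and $\exp$. It consists of analytic functions on the spaces $\R^n$, is closed under derivatives, and generates $\RP$.

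\step{Claim 1.} A square system in $\mathcal A$ has finitely many nonsingular solutions.

Otherwise it has a nonstandard one. Introduce a variable and an equation for each subterm, which preserves nonsingularity. Subtract from each finite variable its standard part, and replace each infinite variable $\xi$ by $1/|\xi|$. Mark the infinite arguments of $\exp$ and the infinite lengths of passages. After clearing denominators we have an infinitesimal point $a\ne0$ of some $M_g$ with $r=n$. This contradicts (F).

\step{Claim 2.} If the system depends on parameters $\lambda_1,\dots,\lambda_l$, the number of nonsingular solutions is bounded.

We use induction on $l$, as in \cite{OA}. Suppose that the number is unbounded along a sequence of parameter values. Regard $\lambda_l$ as a variable, and add a variable for the inverse of the Jacobian determinant. We get closed curves depending on $l-1$ parameters. The function $\lambda_l$ is strictly monotone on each of their components, so the number of components is unbounded. By Sard's theorem there is one point $c$ such that the squared distance to $c$ is a Morse function on all curves of the sequence. It has a minimum on each component. Its critical points are nonsingular solutions of a square system with $l-1$ parameters, a contradiction.

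\medskip
The affine sections of a quantifier free definable set are projections of the sets $\{x\mid G(x,\lambda)=0\}$ for a single $G\in\mathcal A$. Suppose that such a set has at least $N$ components. Split it into $N$ nonempty closed parts. For small $\delta>0$ and generic $c$ near $0$, the function $G^2+\delta|x-c|^2$ is a Morse function with at least $N$ local minima: for large fixed $R$ its sublevel set at height $\delta R^2$ separates the parts. Claim 2, with parameters $(\lambda,\delta,c)$, bounds $N$. Wilkie's theorem applies.
\end{proof}

\section{Corner charts}

We now describe the singularities that we can treat. They are conical at each scale, and the definition is recursive, like that of the corner domains in \cite{Da}.

\begin{dfn}
A {\it model} is either $D=\R^n$, with $k=n$, or a set $D=\R^k\times\Gamma$, where $k<n$ and $\Gamma\subset\R^{n-k}$ is a nonempty open semianalytic cone which is not dense. We put $D(\rho)=D\cap B(0,\rho)$ and identify $\R^k$ with $\R^k\times\{0\}$.
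\end{dfn}

\begin{dfn}
Let $\Phi(x,p)\in\R^n$ and $H(x,p)\in\R$ be analytic for $x\in D(\rho)$ and $p$ near $p_0\in\R^m$, and continuous up to $\partial D$. Let $\det\partial_x\Phi$ be bounded away from $0$. If $k=n$ we call $(\Phi,H)$ a {\it corner chart}. If $k<n$ we do so when the following holds for some $d\in\mathbb N$.
\begin{itemize}
\item[(C1)] $\Phi(y,p)$ is analytic for $y\in\R^k$ near $0$. The rescaled maps
\[\Phi_{y,r,p}(x)=r^{-d}\big(\Phi(y+r^dx,p)-\Phi(y,p)\big),\qquad H_{y,r,p}(x)=H(y+r^dx,p)\]
extend from $r>0$ to analytic functions of $(y,r,p)$ near $(0,0,p_0)$, with values in $W^{1,\infty}(D(2))$ and $H^1(D(2))$ respectively.
\item[(C2)] For every unit vector $\theta\in\{0\}\times\overline\Gamma$ there are a model $D'$ with $k'>k$ and a germ of an analytic diffeomorphism $\psi$, with $\psi(0)=\theta$ and $\psi(D')=D$ near $\theta$, such that $(\Phi_{y,r,p}\circ\psi,H_{y,r,p}\circ\psi)$ is a corner chart with parameter $(y,r,p)$.
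\end{itemize}
\end{dfn}

\begin{dfn}
Let $\Omega$ be bounded and open and let $h\in C(\partial\Omega)$. We call $(\Omega,h)$ {\it corner data} if for each $x_0\in\partial\Omega$ there are finitely many corner charts without parameter such that: $\Phi(0)=x_0$; $\Phi$ maps $D(\rho)$ injectively into $\Omega$ and $\partial D$ into $\partial\Omega$; $H=h\circ\Phi$ on $\partial D$; and for every $\rho>0$ the sets $\Phi(D(\rho))$ cover the germ of $\Omega$ at $x_0$.
\end{dfn}

\begin{rem}\label{poly}
Let $D$ be the interior of a finite union of convex polyhedral cones. If $\Phi$ and $H$ are analytic in a full neighbourhood of $(0,p_0)$ and $\partial_x\Phi$ is invertible, then $(\Phi,H)$ is a corner chart. Indeed, (C1) holds with $d=1$. Near $\theta$ the set $D$ is a cone of the same kind which is invariant under $\R^k+\R\theta$, so (C2) holds by induction with affine $\psi$.
\end{rem}

\begin{rem}\label{iso}
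Let $F_1,\dots,F_s$ be analytic functions of $(x,r)$, $r\in\R$, such that at each point the gradients $\nabla_xF_i$ of the vanishing $F_i$ are independent. Then the linear system
\[\partial_rF_i+\xi\cdot\nabla_xF_i=\mu_iF_i,\qquad i=1,\dots,s,\]
for $(\xi,\mu)$ has full rank, so its solution of least norm is analytic. The flow of $\partial_r+\xi$ is an analytic isotopy which preserves the signs of all $F_i$. The same holds on a sphere, and with further analytic parameters.
\end{rem}

\begin{prop}\label{examples}
In each case of Theorem A, $(\Omega,h)$ is corner data.
\end{prop}

\begin{proof}
Case a) is Remark \ref{poly}.

b) Let $x_0=0$. For the $f_i$ vanishing at $0$, of order $n_i$, put $F_i(\theta,r)=r^{-n_i}f_i(r\theta)$ with $\theta\in S^{n-1}$. By transversality and Euler's identity, Remark \ref{iso} gives an isotopy $\Psi_r$ of the sphere. Let $D$ be the union of those components of the cone $\{F_i(x/|x|,0)>0\text{ for all }i\}$ which correspond to $\Omega$. It is not dense, because $0$ is not an isolated boundary point. Put
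\[k=0,\qquad d=1,\qquad\Phi(x)=|x|\,\Psi_{|x|}(x/|x|),\qquad H=h\circ\Phi.\]
Then $\Phi_r(x)=|x|\Psi_{r|x|}(x/|x|)$ and $H_r=h(r\Phi_r)$ satisfy (C1). Near the unit sphere they are analytic in $(x,r)$, and $D$ is locally analytically equivalent to an orthant times a Euclidean space. So (C2) follows from Remark \ref{poly}.

c) A component of the germ of $\Omega$ at $x_0=0$ has the form $\varphi_0(|x|)<\arg x<\varphi_1(|x|)$, with convergent Puiseux series $\varphi_i$ and $\varphi_0(0)<\varphi_1(0)$. On its two sides $h$ is given by convergent Puiseux series $h_0(|x|)$ and $h_1(|x|)$ with the same constant term. Let $d$ be a common denominator and $D$ the first quadrant. For $x=\varrho e^{i\pi\tau/2}$ put
\[\Phi(x)=\varrho\,e^{i((1-\tau)\varphi_0(\varrho)+\tau\varphi_1(\varrho))},\qquad H(x)=(1-\tau)h_0(\varrho)+\tau h_1(\varrho).\]
The terms $\varrho^{j/d}$ and $\tau\varrho^{j/d}$, $j\ge1$, lie in $H^1(D(2))$, and (C1) follows. Condition (C2) follows as in b).
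\end{proof}

\section{Proofs of Theorems A and B}

We show that each change of scale at a corner is a passage, and then compose these passages.

Fix a corner chart $(\Phi,H)$ and an equation
\begin{equation}\label{pde}
-\operatorname{div}(\mathbf a\nabla u)+\mathbf b\cdot\nabla u+\mathbf cu=f,
\end{equation}
where $\mathbf a$ is symmetric and positive definite and all data are analytic near $(\Phi(0,p_0),p_0)$. Every equation in Theorem A can be put in this form. Let $\mathcal X(\rho)$ be the space of $U\in H^1(D(\rho))$ which vanish on $\partial D$, in the sense that $\chi U\in H^1_0(D)$ for all $\chi\in C_c^\infty(B(0,\rho))$. We call $U\in\mathcal X(\rho)$ a {\it solution with parameter $p$} if $U+H(\cdot,p)$ is a weak solution of the pullback of \eqref{pde} by $\Phi(\cdot,p)$. Let $\mathcal Y$ be the corresponding space on the shell $D\cap\{1/2<|x|<2\}$.

\begin{prop}\label{pass}
Let $k<n$ and let $\rho$ be small. There is a passage $T(w,y,p)$, with parameter $(y,p)$ near $(0,p_0)$ and with values in the bounded operators $\mathcal X(\rho)\oplus\R\to\mathcal Y$, such that
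\[U(y+e^{-w}\,\cdot\,)=T(w,y,p)(U,1)\]
for every solution $U$ with parameter $p$.
\end{prop}

\begin{proof}
Write $\kappa=(y,p)$, $\kappa_0=(0,p_0)$, $\omega=D\cap S^{n-1}$, $V=H^1_0(\omega)$ and $\nu=(n-2)/2$. The inclusion $V\subset L^2(\omega)$ is compact. Poincar\'e's inequality holds in $V$, since $\omega$ is not dense.

\step{Step 1: The equation on a cylinder.} The coefficient of $r^j$ in $\Phi_{y,r,p}$ is homogeneous of degree $1+j/d$ in $x$. The one in $H_{y,r,p}$ is homogeneous of degree $j/d$, and it is constant for $j=0$. So the coefficients of the pulled back equation at $y+x$ are convergent power series in $|x|^{1/d}$, with coefficients in $L^\infty(\omega)$ that are analytic in $\kappa$. The same holds for $H$, with coefficients in $H^1(\omega)$.

The map $\mathbf a(\Phi(y,p),p)^{-1/2}\Phi_{y,0,p}$ is homogeneous of degree $1$. Let $R_\kappa$ be its norm on $\omega$. By Euler's identity $R_\kappa$ is bounded below. So $\ell_\kappa=\log(R_\kappa/R_{\kappa_0})\in W^{1,\infty}(\omega)$ is analytic in $\kappa$ and vanishes at $\kappa_0$. This map pulls the Euclidean metric back to $d\varrho^2+\varrho^2g_\kappa$, where $\varrho=|x|R_\kappa(x/|x|)$ and $g_\kappa$ is a bounded measurable metric on $\omega$.

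Choose a small $\rho_0$ and introduce coordinates $(\sigma,\theta)\in\R_{>0}\times\omega$ by
\[x'=\rho_0e^{-\sigma}\theta/R_{\kappa_0}(\theta),\qquad x=x'+\chi_0(x')\,y.\]
Here $\chi_0$ is smooth, vanishes for $\sigma\le1$, and equals $1$ for $\sigma\ge s_0$. These substitutions preserve $D$. By (C1) the transformed coefficients are analytic in $\kappa$, and for $\sigma>s_0$ they are power series in $e^{-\sigma/d}$. Next substitute
\begin{equation}\label{contour}
\sigma=c(s)+\beta(s)\ell_\kappa(\theta),\qquad v=e^{-\nu c(s)}U.
\end{equation}
Here $c$ is a piecewise linear path in $\C$ with $|c'|=1$, with $c(s)=s$ for $s\le s_0+1$, and with $\Re c$ increasing. The function $\beta$ is $1$-Lipschitz with values in $[0,1]$. It vanishes for $s\le s_0$ and equals $1$ wherever $c'\ne1$. For complex $c$ or $\kappa$ the equation is defined by the chain rule. Where $\beta=1$ we have $\varrho=\rho_0e^{-c(s)}$. Hence, up to a constant factor, the bilinear form of the equation is
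\begin{equation}\label{form}
\int_0^\infty\Big(\frac1{c'}\,m_\kappa(\partial_sv,\partial_s\phi)+c'\,a_\kappa(v,\phi)\Big)ds+\text{perturbation},
\end{equation}
where
\[m_\kappa(v,\phi)=\int_\omega v\phi\,d{\rm vol}_{g_\kappa},\qquad a_\kappa(v,\phi)=\int_\omega\big(g_\kappa(\nabla v,\nabla\phi)+\nu^2v\phi\big)\,d{\rm vol}_{g_\kappa}.\]
The mixed term $\nu\,\partial_sm_\kappa(v,\phi)$ has integrated to $0$. The perturbation is a form of first order in $v$ and $\phi$. Its coefficients are $O(\rho_0^{1/d}e^{-\Re c/d})$, plus a term $O(|\kappa-\kappa_0|)$ on the set where $\beta\ne1$. The source term comes from $f$ and $H$ and is $O(e^{-\Re c/d})$.

We choose first $\rho_0$ and then the neighbourhood of $\kappa_0$ so small that the perturbation is absorbed wherever $c'=1$. Given $U\in\mathcal X(\rho)$, we look for $v$ in the form $\chi e^{-\nu s}U+v_1$. Here $\chi(s)$ is a cutoff which equals $1$ near $0$ and is supported in $s<1$, and $v_1\in H^1_0(\R_{>0}\times\omega)$. For real $c$ and $\kappa$ this problem is uniquely solvable by the Lax--Milgram lemma. If $U$ is a solution, then $e^{\nu s}v$ is $U$ itself, since $U/|x-y|\in L^2$ by Poincar\'e's inequality on $\omega$. The shell $y+e^{-w}\{1/2<|x|<2\}$ lies in $|\sigma-w|<L-1$ for a constant $L$. Restriction to it defines $T$ for real arguments.

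\step{Step 2: Proof of (P1).} Let $c$ follow the real axis up to a point $s_1$, then go straight to $w-L$, and then continue with $c'=1$. Let $\mu$ be the direction of the slanted part. Let $\beta$ return to $0$ within distance $1$ after it. The forms $m_\kappa$ and $a_\kappa$ are symmetric and coercive for real $\kappa$, and $\Re\mu^{-1}=\Re\mu$. Taking $\phi=\bar v$, we see that the real part of \eqref{form} is at least
\[C^{-1}\big(\Re\mu-C|\Im\kappa|-Ce^{-s_1/d}\big)\|v\|_{H^1}^2 .\]
So the problem is uniquely solvable when $\Re\mu>2C(|\Im\kappa|+e^{-s_1/d})$. Restricting $e^{\nu c}v$ to the part $|c-w|<L-1$ of the last piece of the path defines $T(w,\kappa)$.

If we fix the parameter interval of the slanted part, the form depends holomorphically on $(w,\kappa)$. So $T$ is holomorphic. The results for two values of $s_1$ agree for real arguments. They agree wherever both are defined, since this set is connected: shrinking $\Im w$ and $\Im\kappa$ does not leave it. Now take $s_1=\Re w/2$. Then the condition on $\mu$ holds on a domain as in (P1), and $\Re\mu\ge|w|^{-1/2}$ there. The Lax--Milgram lemma gives $\|v\|\le C|w|^2\|(U,1)\|$, and hence $\|T\|\le Ce^{(\nu+1)\Re w}$.

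\step{Step 3: Proof of (P2).} This is Kondratiev's method \cite{Ko} with parameters. Fix a real $\kappa_1$ near $\kappa_0$. Take $c(s)=s$ and $\beta=1$ for $s\ge s_0+1$. Then $v$ is holomorphic in $\kappa$. All maps below are linear in the input $(U,1)$, and all estimates hold in operator norm.

The pencil $a_\kappa-\zeta^2m_\kappa\colon V\to V^*$ is a holomorphic Fredholm family. For real $\kappa$ it fails to be invertible only on a discrete set of nonzero real $\zeta$. Near such a point for $\kappa_1$, reduce to a finite matrix and apply Weierstrass preparation to its determinant. The inverse of the pencil is then a holomorphic operator divided by a monic polynomial $q(\zeta,\kappa)$, whose roots are real for real $\kappa$.

Let $\mathcal E=H^1_0(\R\times\omega)$ and $L_\kappa=-m_\kappa\partial_s^2+a_\kappa$. If $\gamma\in\R$ is not a singular point of the pencil at $\kappa_1$, the spectral theorem shows that $L_{\kappa_1}\colon e^{-\gamma s}\mathcal E\to e^{-\gamma s}\mathcal E^*$ is invertible. The same then holds for $L_\kappa$ with $\kappa$ near $\kappa_1$. The inverse is computed by the Laplace transform on the line $\Re\zeta=\gamma$.

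Let $\chi_1(s)$ be a cutoff which is $0$ for $s\le s_0+1$ and $1$ for large $s$. We claim that for arbitrarily large $\gamma$
\begin{equation}\label{kond}
\chi_1v=\chi_1Z+Y,
\end{equation}
where $Z(s,\kappa)$ is a $V$-valued exponential polynomial near $\kappa_1$ and $Y\in e^{-\gamma s}\mathcal E$ is holomorphic in $\kappa$. This holds for $\gamma=0$ with $Z=0$. Assume it for $\gamma$. The perturbation in \eqref{form} is a power series in $e^{-s/d}$ without constant term, and the source is such a series times $e^{-\nu s}$. Hence
\[L_\kappa(\chi_1v)=\chi_1Z_1+Y_1,\]
where $Z_1$ is a $V^*$-valued exponential polynomial and $Y_1\in e^{-(\gamma+1/d)s}\mathcal E^*$ is supported in a right half line. The Laplace transform of $\chi_1Z_1$ is an entire function divided by the polynomial of $Z_1$. Move the line of the inverse transform from $\Re\zeta=0$ to $\Re\zeta=\gamma'$, where $\gamma+1/(2d)<\gamma'<\gamma+1/d$ and $\gamma'$ is not a pole at $\kappa_1$. The residues add up to
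\begin{equation}\label{res}
\oint e^{-\zeta s}\,\frac{G(\zeta,\kappa)}{q(\zeta,\kappa)}\,d\zeta ,
\end{equation}
with $G$ holomorphic and $q$ monic with real roots for real $\kappa$. This function is annihilated by $q(-\partial_s,\kappa)$. So \eqref{kond} holds for $\gamma'$, and the claim follows.

Finally $U=e^{\nu s}v$ with $s=\sigma-\ell_\kappa(\theta)$. On the shell, $\sigma-w$ is a fixed function of $x$. Substituting this in \eqref{res} gives a $\mathcal Y$-valued exponential polynomial in $w$, because $e^{(\zeta-\nu)\ell_\kappa}$ is a multiplier which is holomorphic in $(\zeta,\kappa)$. For real $\kappa$ the remainder $Y$ contributes $O(e^{-(\gamma-\nu)w})$.
\end{proof}

\begin{prop}\label{local}
Let $\rho$ be small. There are $\rho'>0$ and a box $P'$ around $p_0$ such that $\Phi$ and $H$ are globally subanalytic on $D(\rho')\times P'$, and this set is a finite union of globally subanalytic sets on each of which
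\begin{equation}\label{prod}
U(x)=\Xi(z)\big[T_1(w_1,z),\dots,T_l(w_l,z),(U,1)\big]
\end{equation}
for all solutions $U\in\mathcal X(\rho)$ with parameter $p$. Here $\Xi$ is an analytic family of bounded multilinear forms and the $T_i$ are passages. The arguments $z$ and $e^{-w_i}$ are globally subanalytic functions of $(x,p)$, and $(w_1,\dots,w_l,z)$ stays in a set of the kind allowed in \eqref{gen}.
\end{prop}

\begin{proof}
We use descending induction on $k$. Let $k=n$. On a small ball the equation is coercive for complex $p$ near $p_0$. So the solution with the boundary values of $U$ depends holomorphically on $p$ in $H^1$. The interior estimates for analytic elliptic equations \cite{MN} are uniform in $p$. They extend this solution, with uniform bounds, to a fixed complex neighbourhood of $0$. This gives \eqref{prod} with $l=0$ and $z=(x,p)$.

Let $k<n$. Write $x=y+r^d\theta$ with $y\in\R^k$ and a unit vector $\theta\in\{0\}\times\Gamma$, and put $w=-d\log r$. The rescaled function $U(y+r^d\psi(\cdot))$ is a solution in the chart given by (C2). Its equation is \eqref{pde} with the data $\mathbf a$, $r^d\mathbf b$, $r^{2d}\mathbf c$, $r^{2d}f$ evaluated at $\Phi(y,p)+r^d\xi$. These are analytic in $(\xi,y,r,p)$. So the induction hypothesis applies near each unit vector of $\{0\}\times\overline\Gamma$, and finitely many of the resulting neighbourhoods cover this compact set. By Proposition \ref{pass} the rescaled function is obtained from $T(w,y,p)(U,1)$ by restriction and composition with $\psi$. This is a fixed bounded operator. Inserting it in the formula for the inner chart, at the point $\psi^{-1}(\theta)$, gives \eqref{prod}. The same recursion shows that $\Phi$ and $H$ are globally subanalytic.
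\end{proof}

In view of Proposition \ref{examples}, Theorem A is contained in the following result.

\begin{thm}\label{main}
Let $(\Omega,h)$ be corner data in $\R^n$, $n\ge2$. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ have boundary values $h$ and solve \eqref{pde}, with data analytic near $\overline\Omega$. Then $u$ is definable in $\RP$.
\end{thm}

\begin{proof}
In a corner chart put $U=u\circ\Phi-H$. It is continuous and vanishes on $\partial D$. Test its equation with $\chi^2(|U|-\delta)_+\operatorname{sign}U$, where $\chi$ is a cutoff. This gives an $H^1$ bound which is independent of $\delta>0$. Hence $U\in\mathcal X(\rho)$ for small $\rho$. By Proposition \ref{local}, with $(U,1)$ absorbed in $\Xi$, the functions $U$, $H$ and $\Phi$ are definable on some $D(\rho')$. So $u$ is definable on $\Phi(D(\rho'))$. Near an interior point $u$ is analytic. By compactness $u$ is definable on $\Omega$, and by continuity on $\overline\Omega$.
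\end{proof}

\begin{proof}[Proof of Theorem B]
By compactness it suffices to work near one $p_0\in P$. Apply Remark \ref{iso} along the segments from $p_0$ to $p$. We get diffeomorphisms $\Psi_p$, defined near $\overline{\Omega}_{p_0}$ and analytic in $(x,p)$, with $\Psi_p(\Omega_{p_0})=\Omega_p$. The sets $\Omega_p$ satisfy an exterior cone condition, so $u_p$ is the variational solution. By the Lax--Milgram lemma the function
\[u_p\circ\Psi_p-h(\Psi_p,p)\in H^1_0(\Omega_{p_0})\]
depends analytically on $p$. At each point of $\overline\Omega_{p_0}$ choose an analytic chart $\varphi$ which maps an orthant times a Euclidean space onto the germ of $\Omega_{p_0}$. By Remark \ref{poly}, $\Phi=\Psi_p\circ\varphi$ and $H=h(\Phi,p)$ form a corner chart with parameter $p$. The corresponding solution $U_p\in\mathcal X(\rho)$ is analytic in $p$, so $(U_p,1)$ can again be absorbed in $\Xi$ in \eqref{prod}. Finitely many charts cover $\overline\Omega_{p_0}$, and the theorem follows.
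\end{proof}

We conclude with applications. They use Theorem C and the finiteness theorems for definable sets and families \cite{vdD}.

\begin{cor}
Let $\Omega$ be as in Theorem A. The Green function of $\Omega$ with a given pole and all Dirichlet eigenfunctions of $\Omega$ are definable in $\RP$. For each of these functions, and for each solution in Theorem A, the critical set in $\Omega$ has finitely many components. In particular there are only finitely many critical values and finitely many isolated critical points.
\end{cor}

\begin{proof}
The Green function is the fundamental solution, which is definable in $\R_{\exp}$, minus a Dirichlet solution with analytic boundary values. An eigenfunction $u\in H^1_0(\Omega)$ solves \eqref{pde} with constant $\mathbf c$. In a corner chart with $H=0$ we have $u\circ\Phi\in\mathcal X(\rho)$, so the proof of Theorem \ref{main} applies. Critical sets of definable functions are definable.
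\end{proof}

\begin{cor}
In the situation of Theorem B there is an $N$ such that, for all $p\in P$, the function $u_p$ has at most $N$ isolated critical points and at most $N$ critical values. The level sets $\{u_p=c\}$, with $p\in P$ and $c\in\R$, fall into finitely many homeomorphism types.
\end{cor}

\begin{proof}
These sets form definable families. Apply uniform finiteness and the trivialization theorem.
\end{proof}

\end{document}
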